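\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Counting convex lattice polytopes of given volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_d(V)$ be the number of inequivalent convex lattice $d$-polytopes of volume $V$.
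We show that $V^{-(d-1)/(d+1)}\log N_d(V)$ converges for every $d\ge2$.
Work of Arnold, B\'ar\'any, Pach, Vershik and Yuan had confined this ratio between two positive constants.
In the plane we give a formula for the limit.
It is strictly larger than the value predicted by ellipses, and a typical lattice polygon of area $V$ has lattice width of order $V^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{lattice polytope} we mean a convex polytope in $\bR^d$ with nonempty interior and vertices in $\bZ^d$.
Two of them are \emph{equivalent} when an affine automorphism of $\bZ^d$ takes one to the other.
For a positive multiple $V$ of $1/d!$, let $N_d(V)$ be the number of equivalence classes of volume $V$. Throughout,
\[
\alpha=\frac{d-1}{d+1}~.
\]

The problem of estimating $N_d(V)$ goes back to Arnold, who proved that $V^{1/3}\ll\log N_2(V)\ll V^{1/3}\log V$ \cite{Arnold}.
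Konyagin and Sevastyanov extended the upper bound to all dimensions \cite{KS}.
The logarithm was removed by B\'ar\'any and Pach in the plane \cite{BP}, and by B\'ar\'any and Vershik in general \cite{BV}.
With the lower bound of B\'ar\'any and Yuan \cite{BY}, this gives $\log N_d(V)\asymp V^\alpha$.
It leaves the question of whether the ratio has a limit, and what that limit is (see the survey \cite{Survey}).
As far as we know, this has remained open in every dimension $d\ge2$.

\begin{theorem}\label{thm:exists}
For every $d\ge2$, the limit $\displaystyle c_d=\lim_{V\to\infty}V^{-\alpha}\log N_d(V)$ exists.
\end{theorem}

The same limit is then obtained by counting polytopes of volume at most $V$.
We do not evaluate $c_d$ for $d\ge3$, but we can do so in Arnold's original setting.
With $\phi$ denoting Euler's function, let
\[
\Psi(\beta)=-\sum_{k\ge1}\phi(k)\log\left(1-e^{-\beta k}\right)~.
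\]
This is a decreasing bijection of $(0,\infty)$. Let $B$ be its inverse, and put
\[
F(u)=\int_0^1B\big(ut(1-t)\big)\,dt~,\qquad \Phi(u)=\sqrt u\,F(u)~,\qquad M=\sup_{u>0}\Phi(u)~.
\]

\begin{theorem}\label{thm:plane}
We have $\log N_2(V)=3(2M^2)^{1/3}\,V^{1/3}+O(V^{1/4}\log V)$.
\end{theorem}

There is a natural guess for this constant.
The limit shape theory of B\'ar\'any, Sinai and Vershik \cite{Barany95,Sinai,Vershik,Barany97} counts the lattice polygons in a large dilate of a fixed convex body.
Among bodies of area $V$ the winners are the ellipses, and the logarithm of their count is asymptotic to $3(12\zeta(3))^{1/3}V^{1/3}$.
This guess is too small.
Recall that the \emph{lattice width} of a polygon is the least length of its image under a nonzero integral linear functional.

\begin{theorem}\label{thm:thin}
We have $3(12\zeta(3))^{1/3}<c_2\le3(2\pi^2\zeta(3))^{1/3}$.
Moreover, there are $a,b,c>0$ such that, for large $V$, all but a proportion $\exp(-cV^{1/3})$ of the classes of polygons of area $V$ have lattice width between $aV^{1/3}$ and $bV^{1/3}$.
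\end{theorem}

Our planar upper bound follows in part the work of Aougab and Gaster on curves on the torus with bounded intersection numbers \cite{AG}.
They choose a cusp relative to which a given set of slopes has small height $h$.
They then count the slopes one height at a time, with total error $O(h\log h)$, and compare the count with a positive combination of intersection numbers, each divided by the product of the two heights involved.
We apply the first two steps to the slopes of the edges of a polygon, and our formula for its area resembles their combination. In outline, our proofs run as follows:

\begin{enumerate}
\item Choose a direction in which the polygon has width $H=O(\sqrt V)$.
For fixed $H$, the area becomes a positive combination of normalized intersection numbers of consecutive edges. See \eqref{eq:area}.
\item Count edges height by height. The typical heights are $O(V^{1/6})$, so the arithmetic error is small uniformly in $H$.
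What remains is to maximize the function $\Phi$. See Propositions~\ref{prop:upper} and~\ref{prop:beats}.
\item In higher dimensions we keep the distinguished direction and the integral shears that fix it.
These shears repeat any local configuration periodically along a paraboloid.
We use them to transfer a nearly optimal count at one volume to all sufficiently large volumes.
\end{enumerate}

The closest precedent for Theorem~\ref{thm:thin} is due to B\'ar\'any and Tokushige \cite{BT}.
They also count primitive vectors row by row, and find that lattice $n$-gons of minimal area are long and thin.
The random multiplicities in \S\ref{sec:lower} are Sinai's \cite{Sinai}.
Our strict inequality is caused by the zeros of the zeta function, which are known to enter lower order terms in the enumeration of convex chains \cite{BE} and of Newton polygons \cite{Harashita}.
Here they change the leading constant.

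\subsection*{Organization}
After the preliminaries of \S\ref{sec:prelim}, we bound $N_2$ from above in \S\ref{sec:upper}, study $\Phi$ in \S\ref{sec:beats}, and prove Theorems~\ref{thm:plane} and~\ref{thm:thin} in \S\ref{sec:lower}.
Theorem~\ref{thm:exists} is proved in \S\ref{sec:caps} and \S\ref{sec:all}, which do not depend on the planar results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sets in convex position}
We use two results of B\'ar\'any and Vershik. Implied constants may always depend on $d$.

\begin{theorem}[\cite{BV}]\label{thm:BV}
For $d\ge2$ we have $\log N_d(V)=O(V^\alpha)$.
Every lattice polytope of volume $V$ is equivalent to one in a box $\prod_i[0,w_i]$ with $\prod_iw_i=O(V)$.
\end{theorem}

\begin{lemma}\label{lem:local}
Let $C$ be a convex body containing $d+1$ affinely independent points of a lattice $\Lambda$, and let $v=\vol C/\det\Lambda$.
Each class of $\Lambda$-polytopes has at most $(2+v)^{O(1)}$ members in $C$, and $C\cap\Lambda$ has at most $\exp(O(v^\alpha))$ subsets in convex position.
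\end{lemma}

\begin{proof}
Triangulating $C\cap\Lambda$ shows that it has at most $d!\,v+d$ points.
A polytope is determined by its class and the positions of $d+1$ affinely independent vertices.
This gives the first claim, and with Theorem~\ref{thm:BV} it gives the second for full-dimensional subsets.
Any other subset becomes a full-dimensional set in convex position after adding at most $d+1$ points of $C\cap\Lambda$.
\end{proof}

\subsection{Chains, heights, and intersection numbers}
We take the slope of a vector $(x,y)$ to be $x/y$.
The \emph{height} $k(s)$ of a rational slope $s$ is its reduced denominator, and $\iota(e,e')=|\det(e,e')|$ is the intersection number of two integer vectors.

\begin{definition}
A \emph{chain} of height $H$ is a convex piecewise linear function $f:[0,H]\to\bR$ with $f(0)=0$, whose graph $x=f(y)$ has its vertices and endpoints in $\bZ^2$.
We write $D(f)$ for the area between the graph and its chord.
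\end{definition}

Equivalently, a chain assigns a multiplicity $n(s)\ge0$ to each rational slope, with $\sum_sn(s)k(s)=H$.
Put $Y(s)=\sum_{s'\le s}n(s')k(s')$.
Let the edge vectors be $e_i=(x_i,k_i)$, in order, and let $e_i$ and $e_{i+1}$ meet at level $y_i$.
The slope jumps there by $\iota(e_i,e_{i+1})/(k_ik_{i+1})$.
Since $D$ is linear in $f$, we obtain
\begin{equation}\label{eq:area}
D(f)=\sum_i\frac{y_i(H-y_i)}2\cdot\frac{\iota(e_i,e_{i+1})}{k_ik_{i+1}}=\frac12\int_\bR Y(s)\big(H-Y(s)\big)\,ds~.
\end{equation}
An integral shear adds an integer to every slope. We call a chain \emph{normalized} if its least slope lies in $[0,1)$.

A planar convex body of area $V$ and lattice width $H$ satisfies $H^2\le8V/3$ \cite{FM}.
Place a polygon of lattice width $H$ in the strip $0\le y\le H$.
Its left side and its reflected right side are translates of chains $f_1$ and $f_2$.
If its bottom and top have lengths $a,b\ge0$, then
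\begin{equation}\label{eq:split}
V=\tfrac12(a+b)H+D(f_1)+D(f_2)~.
\end{equation}
The class of the polygon is determined by $a$, $b$ and the normalizations of $f_1$ and $f_2$, since $b-a$ determines the shear of one side relative to the other.

\subsection{Estimates for $\Psi$}
Put $\kappa=\zeta(3)/\zeta(2)$ and $M_0=\pi\sqrt\kappa=\sqrt{6\zeta(3)}$.

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item If $I$ is an interval of length $\ell$, and $0<\beta_0\le\min(\beta,\frac12)$, then
\[
-\sum_{s\in I\cap\mathbb Q}\log\big(1-e^{-\beta k(s)}\big)=\ell\,\Psi(\beta)+O\big(\beta_0^{-1}\log\beta_0^{-1}\big)~.
\]
There is no error if $I$ is half-open and $\ell$ is an integer.
\item As $\beta\to0$ we have $\Psi(\beta)=\kappa\beta^{-2}\big(1+O(\beta\log\beta^{-1})\big)$.
\item The function $\Phi$ is continuous and at most $\pi\sqrt{\zeta(3)}$. It tends to $0$ as $u\to0$, and to $M_0$ as $u\to\infty$.
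\item Both $B(v)+\log v$ and $Q(v)=-vB'(v)$ extend smoothly to $[0,\infty)$, and $Q>0$.
For $v$ bounded, $|\Psi'(B(v))|\asymp\Psi''(B(v))\asymp v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By M\"obius inversion, $I$ contains $\ell\phi(k)+O(\tau(k))$ slopes of height $k$, where $\tau$ counts divisors.
It contains exactly $\ell\phi(k)$ in the special case.
Now (1) and (2) follow by partial summation from $\sum_{k\le x}\tau(k)=O(x\log(2+x))$ and $\sum_{k\le x}\phi(k)=3x^2/\pi^2+O(x\log(2+x))$.

For (4), note that $\Psi$ is a power series in $q=e^{-\beta}$, convergent for $|q|<1$, with nonnegative coefficients and leading term $q$.
Hence $q$ and $q/v$ are smooth positive functions of $v=\Psi>0$, and both extend smoothly to $v=0$, where $q/v=1$.

Finally, $\phi(k)\le k$ gives $\Psi(\beta)\le\sum_n\big(4n\sinh^2(\beta n/2)\big)^{-1}\le\zeta(3)\beta^{-2}$.
So $\sqrt vB(v)$ is at most $\sqrt{\zeta(3)}$. It tends to $0$ as $v\to0$ and to $\sqrt\kappa$ as $v\to\infty$.
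As $\int_0^1(t(1-t))^{-1/2}dt=\pi$, dominated convergence gives (3).
\end{proof}

\section{Counting chains using heights}\label{sec:upper}

Let $V$ be large, and set
\[
\lambda=(2M^2)^{1/3}V^{-2/3}~,\qquad\epsilon=V^{-1/12}\log V~,\qquad u_H=\tfrac12e^{-\epsilon}\lambda H^2~.
\]
The choice of $\lambda$ is such that $M\sqrt{2/\lambda}=\lambda V$.

\begin{proposition}\label{prop:upper}
Uniformly in $H$, the number of classes of polygons of area $V$ and lattice width $H$ is at most
\[
\exp\left(\lambda V\Big(1+\frac{2\Phi(u_H)}M\Big)+O(V^{1/4}\log V)\right)~.
\]
\end{proposition}

\begin{proof}
We may assume $2\le H\le2\sqrt V$, as there are only $O(V)$ classes of width one.
Let $Z$ be the sum of $e^{-\lambda D(f)}$ over the normalized chains of height $H$ with $D(f)\le V$.
By \eqref{eq:split}, there are at most $(2V+1)^2e^{\lambda V}Z^2$ classes to count.
Since $HF(u_H)=e^{\epsilon/2}\lambda V\,\Phi(u_H)/M$, it is enough to show that
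\begin{equation}\label{eq:Z}
\log Z\le HF(u_H)+O(V^{1/4}\log V)~.
\end{equation}

Put $W(y)=\lambda y(H-y)/2$.
Choose real levels $1=y_0\le\dots\le y_m=H-1$ so that $\log\frac y{H-y}$ increases by at most $\epsilon$ at each step, with $1\le m=O(V^{1/12})$.
Then $W$ varies by a factor of at most $e^\epsilon$ on $[y_{j-1},y_j]$.
Let $v_j$ be its minimum there, and let $\beta_j=B(v_j)$.
Since $W=O(V^{1/3})$, we have $\beta_j\gg V^{-1/6}$.

Given a chain, let $s_0$ be its least slope, and for $j\ge1$ let $s_j$ be the least $s$ with $Y(s)>y_j$. Thus $s_m$ is its greatest slope.
The \emph{skeleton} of the chain consists of $s_0,\dots,s_m$ and their multiplicities.
By \eqref{eq:area}, all slopes lie in $[0,2V+1]$, so there are $\exp(O(m\log V))$ skeletons.

Fix a skeleton, and put $\ell_j=s_j-s_{j-1}$.
On $[s_{j-1},s_j)$ we have $y_{j-1}\le Y\le y_j$. Hence \eqref{eq:area} gives $\lambda D(f)\ge\sum_j\ell_jv_j$.
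Also, the edges with slopes in $(s_{j-1},s_j)$ have total height at most $y_j-y_{j-1}$.
By Lemma~\ref{lem:psi}(1), the number of ways to choose them is at most
\[
e^{\beta_j(y_j-y_{j-1})}\prod_{s_{j-1}<s<s_j}\big(1-e^{-\beta_jk(s)}\big)^{-1}
=\exp\Big(\beta_j(y_j-y_{j-1})+\ell_jv_j+O(V^{1/6}\log V)\Big)~.
\]
The terms $\ell_jv_j$ cancel against the weight $e^{-\lambda D(f)}$.
Summing over skeletons, we find
\[
\log Z\le\sum_j\beta_j(y_j-y_{j-1})+O(mV^{1/6}\log V)\le\int_0^HB\big(e^{-\epsilon}W(y)\big)\,dy+O(V^{1/4}\log V)~,
\]
which is \eqref{eq:Z}.
\end{proof}

\section{Finding a width that beats the ellipse}\label{sec:beats}

Round polygons have $H\asymp\sqrt V$, so for them $\Phi(u_H)\to M_0$.
Accordingly, $3(2M_0^2)^{1/3}$ is the ellipse constant of the introduction.

\begin{proposition}\label{prop:beats}
We have $M>M_0$. Consequently $\Phi$ attains its supremum.
\end{proposition}

\begin{proof}
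Termwise integration gives, for $\Re s>2$,
\[
\widehat\Psi(s)=\int_0^\infty\Psi(\beta)\beta^{s-1}d\beta=\frac{\Gamma(s)\,\zeta(s+1)\,\zeta(s-1)}{\zeta(s)}~.
\]
The right side vanishes at $s=1$. In $\Re s>0$ it has a simple pole at $s=2$.
Its other poles there are exactly the nontrivial zeros $\rho$ of $\zeta$, because $\zeta(\rho\pm1)\ne0$. None of these zeros is real.

For $0<\Re z<\frac12$, Fubini's theorem gives
\begin{equation}\label{eq:mellin}
\widehat F(z)=\int_0^\infty F(u)u^{z-1}du=\frac{\Gamma(1-z)^2}{z\,\Gamma(2-2z)}\,J(z)~,\qquad\text{where } J(z)=\int_0^\infty\Psi(\beta)^z\,d\beta~.
\end{equation}
To continue $J$, put $\Psi_0=\kappa\beta^{-2}$ and $E(\beta,z)=\Psi^z-(1-z)\Psi_0^z-z\Psi_0^{z-1}\Psi$.
By Lemma~\ref{lem:psi}(2) and Taylor's theorem, $E=O(\beta^{2-2\Re z}\log^2\beta)$ as $\beta\to0$, locally uniformly in $z$.
So the identity
\[
J(z)=\frac{(1-z)\kappa^z}{1-2z}+z\kappa^{z-1}\Big(\widehat\Psi(3-2z)-\int_1^\infty\Psi\,\beta^{2-2z}d\beta\Big)+\int_0^1E\,d\beta+\int_1^\infty\Psi^z\,d\beta
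\]
continues $J$ meromorphically to $0<\Re z<\frac32$, and its three integrals are holomorphic in this strip.
Since $E(\beta,1)=0$ and $\widehat\Psi(1)=0$, we have $J(1)=0$.

In the strip, the factor multiplying $J$ in \eqref{eq:mellin} has no zeros, and its only pole is a simple one at $z=1$.
Therefore $\widehat F$ has a pole at each point $(3-\rho)/2$, at most a simple pole at $\frac12$, and no other poles in the strip.

Suppose that $M\le M_0$. Then the integrand of
\[
R(z)=\int_1^\infty\big(M_0u^{-1/2}-F(u)\big)u^{z-1}du=\frac{M_0}{\frac12-z}-\widehat F(z)+\int_0^1F(u)u^{z-1}du
\]
is nonnegative for real $z$.
As $\Phi(u)\to M_0$, we have $(\frac12-z)R(z)\to0$ when $z\uparrow\frac12$, so $R$ is regular at $\frac12$.
Thus $R$ is regular along all of $(0,\frac32)$.
By Landau's theorem, such an integral with nonnegative integrand is singular at its abscissa of convergence \cite[Lem.~15.1]{MV}.
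So the integral converges, and is holomorphic, for $\Re z<\frac32$.
This contradicts the poles at $(3-\rho)/2$.
The last claim now follows from Lemma~\ref{lem:psi}(3).
\end{proof}

\begin{remark}
The poles used here carry the factor $\Gamma(\rho)$, which has modulus below $10^{-9}$ already at the first zero.
We therefore expect $M-M_0$ to be extremely small, though we do not prove this.
\end{remark}

\section{From chains to polygons}\label{sec:lower}

Fix $u$ with $\Phi(u)=M$, and write $F=F(u)$. The equation $\Phi'(u)=0$ reads
\begin{equation}\label{eq:critical}
\int_0^1Q\big(ut(1-t)\big)\,dt=\tfrac12F~.
\end{equation}

\begin{lemma}\label{lem:many}
Let $m$ be a large integer and $H=m^2$.
There are at least $\exp(\frac32HF-O(m^{3/2}))$ chains of height $H$ whose slopes lie in $[0,O(m^3)]$ and which satisfy $D(f)\le(1+O(1/m))\,H^3F/(4u)$.
\end{lemma}

\begin{proof}
For $1\le j\le m$, let $v_j$ be the maximum of $ut(1-t)$ on $[\frac{j-1}m,\frac jm]$, and let $\beta_j=B(v_j)$.
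Then $1/m\ll v_j\ll1$. By Lemma~\ref{lem:psi}(4) and \eqref{eq:critical},
\begin{equation}\label{eq:sums}
\sum_j\beta_j=mF+O(\log m)~,\qquad\sum_jQ(v_j)=\tfrac12mF+O(1)~.
\end{equation}
For a large constant $C$, let $\ell_j=\lfloor(m-C\sqrt m)/|\Psi'(\beta_j)|\rfloor=O(m^2)$.
Since $Q(v_j)=v_j/|\Psi'(\beta_j)|$, we have $\ell_jv_j=mQ(v_j)-O(\sqrt m)$ and $(\ell_j+1)v_j\le mQ(v_j)$.

Put $a_1=0$ and $a_{j+1}=a_j+\ell_j+1$.
Give the slopes $s\in[a_j,a_j+\ell_j)$ independent multiplicities, with the value $i$ having probability proportional to $e^{-\beta_jk(s)i}$.
Their total height $T$ has mean $\ell_j|\Psi'(\beta_j)|$ and variance $\ell_j\Psi''(\beta_j)=O(m)$, where the constant does not depend on $C$.
By Chebyshev's inequality, $m-O(\sqrt m)\le T\le m$ with probability at least $\frac12$.
An outcome of height $T$ has probability $\exp(-\beta_jT-\ell_jv_j)$.
So the number of outcomes with $T\le m$ is at least
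\[
\tfrac12\exp\big(\beta_j(m-O(\sqrt m))+\ell_jv_j\big)~.
\]

Choose one such outcome for each $j$, and give the integer slope $a_j+\ell_j$ multiplicity $m-T$.
Different choices give different chains of height $H$, and by \eqref{eq:sums} there are enough of them.
On $[a_j,a_{j+1})$ we have $(j-1)m\le Y\le jm$.
Hence \eqref{eq:area} gives $D(f)\le\frac{H^2}{2u}\sum_j(\ell_j+1)v_j$, and \eqref{eq:sums} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The upper bound follows by summing Proposition~\ref{prop:upper} over $H$.

For the lower bound, take the largest $m$ for which Lemma~\ref{lem:many} guarantees $2D(f)\le V-V^{11/12}$.
Then $H=(2uV/F)^{1/3}(1+O(V^{-1/12}))$.
For two chains $f_1,f_2$ from the lemma, put $p=\lceil(f_1(H)+f_2(H))/H\rceil=O(\sqrt V)$.
For a positive integer $a$, consider the lattice polygon
\[
\{(x,y):\ 0\le y\le H,\ \ f_1(y)\le x\le a+py-f_2(y)\}~.
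\]
By \eqref{eq:split} its area is $V_0+aH$, where $V_0=D(f_1)+D(f_2)+O(H^2)$ does not depend on $a$.
Write the integer $2(V-V_0)$ as $a(2H+1)+a'$ with $0\le a'\le2H$.
Then $a\gg V^{7/12}$, so $a-a'\ge p$.
We may therefore attach the trapezoid with vertices $(0,0),(a,0),(a',-1),(0,-1)$ without losing convexity.
The result has area exactly $V$.

The polygon and $p$ determine $f_1$ and $f_2$.
All of these polygons lie in a box of area $V^{O(1)}$, so by Lemma~\ref{lem:local} each class occurs at most $V^{O(1)}$ times. Thus
\[
\log N_2(V)\ge3HF-O(V^{1/4})=3(2uF^2)^{1/3}V^{1/3}-O(V^{1/4})~.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
The bounds on $c_2$ restate $M_0<M\le\pi\sqrt{\zeta(3)}$.
By Lemma~\ref{lem:psi}(3), we have $\Phi\le(M+M_0)/2$ outside a compact subinterval of $(0,\infty)$.
Since $u_H\asymp H^2V^{-2/3}$, the claim on widths follows by comparing Proposition~\ref{prop:upper} with Theorem~\ref{thm:plane}.
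\end{proof}

\section{Counting in caps}\label{sec:caps}

Now let $d\ge2$ be arbitrary, and let $\bar c=\limsup V^{-\alpha}\log N_d(V)$, so that $0<\bar c<\infty$.

\subsection{An extremal sequence}\label{sec:sequence}
Choose volumes $V_n\to\infty$ realizing $\bar c$.
In Theorem~\ref{thm:BV} we may take $w_1\ge\dots\ge w_d\ge1$ to be powers of two.
There are $O((\log V_n)^d)$ such boxes, and we pick one that accommodates the most classes.
Rescale it to the unit cube, so that $\bZ^d$ becomes
\[
\Lambda_n=w_1^{-1}\bZ\oplus\dots\oplus w_d^{-1}\bZ~,\qquad w_i=w_i(n)~.
\]
The rescaled polytopes have volume $V_n\det\Lambda_n\asymp1$.
The compact convex subsets of the cube form a compact space in the Hausdorff metric, so we can apply the pigeonhole principle to finite nets whose mesh tends to zero slowly.
Along a subsequence, we obtain a convex body $K$ and families $\cP_n$ of $\Lambda_n$-polytopes converging uniformly to $K$, with
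\begin{equation}\label{eq:extremal}
(\det\Lambda_n)^\alpha\log\#\cP_n\longrightarrow\bar c\,(\vol K)^\alpha~.
\end{equation}

We must have $w_d\to\infty$.
Otherwise the vertices would lie in a bounded number of hyperplanes along a subsequence.
Lemma~\ref{lem:local} in dimension $d-1$ (or a trivial count if $d=2$) would then give $\log\#\cP_n=O(V_n^{(d-2)/d}+\log V_n)=o(V_n^\alpha)$.

After passing to a further subsequence and rescaling the axes by fixed powers of two, there is an index $k$ such that $w_1=\dots=w_k$ and $w_j/w_1\to0$ for $j>k$.
We call the first coordinate \emph{vertical}, and write points as $(z,x)\in\bR\times\bR^{d-1}$. Put
\[
\delta_r(z,x)=(r^2z,rx)~,\qquad u_s(z,x)=(z+s\cdot x,\,x)~,\qquad\Pi=\{z\ge|x|^2\}~.
\]
The shear $u_s$ preserves $\Lambda_n$ whenever $s\in\bZ^{d-1}$.

\subsection{Sets supported in a cap}

\begin{definition}
Let $\Lambda$ be a translate of a lattice, $L$ a closed convex set, and $C\subset L$ bounded.
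We write $\cX_\Lambda(L,C)$ for the family of sets $X\subset\Lambda\cap C$ with the following property: each $\xi\in X$ lies in a closed half-space $Z$ such that $Z\cap X=\{\xi\}$ and $Z\cap L\subset C$.
\end{definition}

Such sets are in convex position. If $C_1,\dots,C_m$ are disjoint subsets of $C$, then taking unions shows that
\begin{equation}\label{eq:glue}
\#\cX_\Lambda(L,C)\ge\prod_i\#\cX_\Lambda(L,C_i)~.
\end{equation}
Write $L_h=L\cap\{z\le h\}$. We say that $L$ is \emph{$\theta$-close} if $L_2$ is within Hausdorff distance $\theta$ of $\Pi_2$.

\begin{lemma}\label{lem:compare}
Given $0<h<h'<2$, the following holds for all small $\theta>0$.
If $\Lambda$ has covering radius at most $\theta$, then some translation preserving $\Lambda$ maps $\cX_\Lambda(L,L_h)$ into $\cX_\Lambda(L',L'_{h'})$ for all $\theta$-close sets $L$ and $L'$.
\end{lemma}

\begin{proof}
Take a lattice vector $v$ within $\theta$ of $(\sqrt\theta,0)$.
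The distance from $\Pi_h+(\sqrt\theta,0)$ to the complement of $\Pi_2$ is $\gg\sqrt\theta$, so $L_h+v\subset L'$ for small $\theta$.
It remains to show that if a half-space $Z$ satisfies $\emptyset\ne Z\cap L\subset L_h$, then $(Z+v)\cap L'\subset L'_{h'}$.

Suppose this fails along a sequence $\theta\to0$.
Then the convex set $(Z+v)\cap L'$ contains a point with $z\le h+o(1)$, and also a point with $z=h'$.
A limit $Z_\infty$ of the half-spaces therefore contains a point of $\Pi$ with $z\le h$ and a point of $\Pi$ with $z=h'$.
Since $\Pi$ is strictly convex, the interiors of $Z_\infty$ and $\Pi$ share a point with $h<z<h'$.
This point eventually lies in $Z\cap L$, a contradiction.
\end{proof}

\subsection{The local density}
For an invertible affine map $g$, let $S_\Lambda(g)=\log\#\cX_\Lambda(g\Pi,g\Pi_1)$.
For $A\in\GL_d(\bR)$, let $e_n^+(A)$ and $e_n^-(A)$ be the maximum and minimum of
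\[
\left(\frac{\det\Lambda_n}{|\det A|}\right)^\alpha S_{\Lambda_n}(g)
\]
over the affine maps $g$ with linear part $A$.
Fix a nonprincipal ultrafilter $\omega$, and put $e^\pm=\lim_\omega e_n^\pm$.
By Lemma~\ref{lem:local}, these two functions are bounded.

For each $\rho>1$ close to $1$, there is an open neighborhood $U$ of the identity in $\GL_d(\bR)$ such that
\begin{equation}\label{eq:robust}
\lim\nolimits_\omega e_n^+(AA_n)\le\rho^d\,e^-(A\delta_\rho)\qquad\text{for all $A$ and all sequences $A_n\in U$.}
\end{equation}
Indeed, the covering radius of $\Lambda_n$ tends to zero, so a lattice translation makes the translation parts of the two affine maps agree up to $o(1)$.
Then Lemma~\ref{lem:compare} applies, in the coordinates given by $A$, with $1<h<h'=\rho^2$.
The normalizations differ by the factor $\rho^{d-1}|\det A_n|^{-\alpha}\le\rho^d$.

By \eqref{eq:robust} we may define
\[
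\Theta(A)=\limsup_{r\to0}e^+(A\delta_r)=\limsup_{r\to0}e^-(A\delta_r)~.
\]
Also by \eqref{eq:robust}, this value is unchanged if we replace $e^+$ by its upper semicontinuous envelope and take $r$ rational. So $\Theta$ is a bounded Borel function.
We call $A\{z=0\}$ the \emph{tangent hyperplane} of $A$.

\begin{lemma}\label{lem:shear}
There is a set $\cG$ of non-vertical linear hyperplanes, of full measure, such that $\Theta(u_sA)=\Theta(A)$ whenever $s\in\bR^{d-1}$ and the tangent hyperplanes of $A$ and $u_sA$ lie in $\cG$.
\end{lemma}

\begin{proof}
Let $G$ be the group of block matrices $\left(\begin{smallmatrix}\gamma&*\\0&I\end{smallmatrix}\right)$ with $\gamma\in\SL_k(\bR)$ and $*$ real.
Let $G_0$ be the subgroup with $\gamma\in\SL_k(\bZ)$.
Since $w_j/w_1\to0$ for $j>k$, each $g\in G_0$ is a limit of automorphisms $g_n$ of $\Lambda_n$.
We have $e_n^+(g_nA)=e_n^+(A)$, so \eqref{eq:robust} gives $\Theta(gA)=\Theta(A)$ for $g\in G_0$.
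If $k=1$ then $u_s\in G_0$, and we are done. Assume that $k\ge2$.

Let $p(z,x)=(az,Rx+zc)$ be a linear automorphism preserving $\{z=0\}$.
As $r\to0$, the map $\delta_r^{-1}p\,\delta_r$ tends to $(z,x)\mapsto(az,Rx)$. So \eqref{eq:robust} has two more consequences:
\begin{enumerate}
\item[(a)] $\Theta(Ap)=\Theta(A)$ when $a=1$ and $R=I$;
\item[(b)] $\Theta(Ap)\to\Theta(A)$ as $p\to I$, uniformly in $A$.
\end{enumerate}
Let $\bar\Theta(A)$ be the average of $\Theta(gA)$ over the probability space $G_0\backslash G=\SL_k(\bZ)\backslash\SL_k(\bR)$.
Then $\bar\Theta$ is left $G$-invariant, and it also satisfies (b).

Suppose that the tangent hyperplane $\ker\nu$ of $A$ is non-vertical.
Pick a nonzero $b\in\ker\nu$ in the span of the first $k$ axes.
The maps $y\mapsto y+t\nu(y)b$ form a one-parameter subgroup of $G$, whose image in $\SL_k(\bR)$ is unipotent and nontrivial.
By (a), the function $g\mapsto\Theta(gA)$ is right-invariant under this subgroup.
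By Moore's theorem, an unbounded one-parameter subgroup acts ergodically on $\SL_k(\bZ)\backslash\SL_k(\bR)$ \cite{Moore}.
Hence $\Theta(gA)=\bar\Theta(gA)$ for almost every $g\in G$.

By Fubini's theorem, $\Theta=\bar\Theta$ almost everywhere on $\GL_d(\bR)$.
So for almost every hyperplane, equality holds for almost every $A$ with that tangent hyperplane, and then by (b) for every such $A$.
Since $u_s\in G$, the lemma follows.
\end{proof}

Call $A$ \emph{regular} if $A(1,0)=(\pm1,0)$ and its tangent hyperplane lies in $\cG$.
The next proposition turns a density measured on small caps, as $n\to\infty$, into a density on large caps for a single $n$.

\begin{proposition}\label{prop:periodic}
Let $A$ be regular and $\eta>0$. For $\omega$-almost every $n$ there is an $R_0$ such that
\[
e_n^-(u_sA\delta_R)\ge\Theta(A)-\eta\qquad\text{for all $s\in\bR^{d-1}$ and $R\ge R_0$.}
\]
\end{proposition}

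\begin{proof}
The maps $\sigma_c(z,x)=(z+2c\cdot x+|c|^2,\,x+c)$ preserve $\Pi$, and $\sigma_c\delta_r\Pi_1$ is the cap of $\Pi$ over the ball with center $c$ and radius $r$.
Disjoint balls give disjoint caps, and nested balls give nested caps.
Because $A$ preserves the vertical axis, the linear part of $A\sigma_c$ is $u_{s(c)}A$, where $c\mapsto s(c)$ is a linear isomorphism.
Therefore $e_n^-(u_{s(c)}A\delta_r)$ is periodic in $c$ with respect to the lattice $\{c:s(c)\in\bZ^{d-1}\}$.

Let $\eta'>0$. By Lemma~\ref{lem:shear}, for almost every $c$ there are arbitrarily small $r$ with
\[
e^-(u_{s(c)}A\delta_r)>\Theta(A)-\eta'~.
\]
By Vitali's theorem, we can find finitely many disjoint closed balls with this property, lying in the interior of a period cell and covering a proportion at least $1-\eta'$ of it.
For $\omega$-almost every $n$, the same inequalities hold with $e_n^-$ in place of $e^-$. They then hold for all periodic translates of these balls.

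Consider any ball of large radius $R$. The translates that it contains have radii $r_j$ with $\sum r_j^{d-1}\ge(1-2\eta')R^{d-1}$.
Apply \eqref{eq:glue} to the corresponding caps of any translate of $A\Pi$.
Since $(\det\delta_r)^\alpha=r^{d-1}$, this proves the claim once $\eta'$ is small enough.
\end{proof}

\section{From one volume to all volumes}\label{sec:all}

We need some standard convex geometry.
The boundary of a convex body $L$ is twice differentiable almost everywhere.
Its \emph{affine surface measure} $\mu_L$ is the finite measure whose density is the $(d+1)$st root of the Gauss curvature.
The Gauss curvature is the density of the absolutely continuous part of the curvature measure, so boundary points whose normals lie in a null set are $\mu_L$-null \cite{Schneider}.

\begin{lemma}\label{lem:cover}
For any convex body $L$ and $\eta>0$, some neighborhood of $\partial L$ is covered by finitely many convex bodies $D_j$ with $\sum_j(\vol D_j)^\alpha=O(\mu_L(\partial L)+\eta)$.
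\end{lemma}

\begin{proof}
Let $w(\epsilon)$ be the volume of the union of all caps of $L$ of volume at most $\epsilon$.
For small $\epsilon$, the economic cap covering theorem covers this union by $O(w(\epsilon)/\epsilon)$ caps of volume $O(\epsilon)$ \cite{BL}.
As $\epsilon\to0$, the quantity $\epsilon^{\alpha-1}w(\epsilon)$ tends to a dimensional constant times $\mu_L(\partial L)$ \cite{SW}.
Take $\epsilon$ small, and enlarge the caps slightly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Let $K$, $\Lambda_n$ and $\cP_n$ be as in \S\ref{sec:sequence}, and fix a small $\eta>0$.
The constants in the terms $O(\eta)$ below depend only on $d$ and $K$.

\smallskip
\noindent\emph{Step 1: reserving some corners.}
These will be used at the end to adjust the volume. Let
\[
T=\{y\in\bR^d:\ y_d\le q_d~,\ \ |y_i-q_i|\le a+m(q_d-y_d)\text{ for }i<d\}~.
\]
Here $q$ is an interior point of $K$ with dyadic coordinates, $a>0$ is a dyadic number so small that the $2^{d-1}$ vertices of $T$ are interior to $K$, and $m$ is a positive integer.
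Taking $q_d$ close to $\max_Ky_d$, and then $m$ large, we arrange that $\mu_K(\partial K\setminus\operatorname{int}T)<\eta$.

At a vertex $v$ of $T$, the edge directions are signed coordinate vectors $f_1,\dots,f_{d-1}$ and $f_d=(\pm m,\dots,\pm m,-1)$.
Choose a dyadic $a'>0$ so that the \emph{corners} $\conv(v,v+a'f_1,\dots,v+a'f_d)$ are disjoint and lie in $T\cap\operatorname{int}K$.
Each corner has volume $v_0=(a')^d/d!$.

\smallskip
\noindent\emph{Step 2: choosing caps.}
Let $\theta$ be valid in Lemma~\ref{lem:compare} for both $(h,h')=(1-\eta,1)$ and $(h,h')=(1,1+\eta)$.
At $\mu_K$-almost every $p\in\partial K$, the boundary is twice differentiable with positive curvature, and its tangent hyperplane is parallel to a member of $\cG$.
The Taylor expansion at $p$ provides a regular $A_p$ such that, with $g=p+A_p\delta_r$, the body $g^{-1}K$ is $\frac\theta2$-close for all small $r$.
By Lebesgue differentiation, for $\mu_K$-almost every $p$ and all small $r$, the part of $\partial K$ in the cap $K\cap g\{z\le1\}$ has $\mu_K$-measure $\asymp|\det g|^\alpha$.

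We apply Vitali's theorem to the vertical projections of these caps, separately on the upper and lower sides of $K$.
(The theorem allows the eccentricity to depend on the point \cite[IV.3]{Saks}.)
This yields finitely many disjoint caps $C_i=K\cap g_i\{z\le1\}$, where $g_i=p_i+A_i\delta_{r_i}$, with the following properties:
\begin{itemize}
\item each $A_i$ is regular, each $g_i^{-1}K$ is $\frac\theta2$-close, and $e^+(A_i\delta_r)<\Theta(A_i)+\eta$ for $r\le2r_i$;
\item $\mu_K(\partial K\setminus\bigcup C_i)<2\eta$, and $\sum_i|\det g_i|^\alpha=O(\mu_K(\partial K))$;
\item the caps lie in $T$, avoid the corners, and have total volume less than $v_0/4$.
\end{itemize}
Put $\Sigma=\sum_i\Theta(A_i)|\det g_i|^\alpha$.

\smallskip
\noindent\emph{Step 3: the caps account for $\cP_n$.}
Let $n$ be large and $P\in\cP_n$.
The vertices of $P$ in $g_i\{z\le1\}$ form a member of $\cX_{\Lambda_n}(P,P\cap g_i\{z\le1\})$, and $g_i^{-1}P$ is $\theta$-close.
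By Lemma~\ref{lem:compare}, one translation, independent of $P$, maps all of these vertex sets into $\cX_{\Lambda_n}(g_i\Pi,g_i\Pi_{1+\eta})$.

The other vertices of $P$ lie within $o(1)$ of $\partial L$, where $L$ is the closure of $K\setminus\bigcup C_i$.
This is a convex body with $\mu_L(\partial L)<2\eta$.
By Lemmas~\ref{lem:cover} and~\ref{lem:local}, there are at most $\exp(O(\eta)(\det\Lambda_n)^{-\alpha})$ possibilities for these vertices.
Taking the limit along $\omega$ and using \eqref{eq:extremal}, we get
\begin{equation}\label{eq:account}
\bar c\,(\vol K)^\alpha\le\Sigma+O(\eta)~.
\end{equation}

\smallskip
\noindent\emph{Step 4: refining a single lattice.}
Fix an $n$ for which Proposition~\ref{prop:periodic} holds for every $A_i$, so large that the corners have their vertices in $\Lambda_n$.
For a positive integer $t$, put $\Lambda^t=\delta_t^{-1}\Lambda_n$.
Then $S_{\Lambda^t}(g)=S_{\Lambda_n}(\delta_tg)$.
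Since $A_i$ preserves the vertical axis, $\delta_tA_i=u_sA_i\delta_t$ for some $s$.
So for large $t$, Lemma~\ref{lem:compare} and Proposition~\ref{prop:periodic} give
\[
\log\#\cX_{\Lambda^t}(K,C_i)\ge S_{\Lambda^t}\big(g_i\delta_{\sqrt{1-\eta}}\big)\ge\big(\Theta(A_i)-O(\eta)\big)\left(\frac{|\det g_i|}{\det\Lambda^t}\right)^\alpha~.
\]
By \eqref{eq:glue} and \eqref{eq:account}, the family $\cX^t=\cX_{\Lambda^t}(K,\bigcup C_i)$ satisfies
\begin{equation}\label{eq:final}
\log\#\cX^t\ge\big(\bar c-O(\eta)\big)\left(\frac{\vol K}{\det\Lambda^t}\right)^\alpha~.
\end{equation}

\smallskip
\noindent\emph{Step 5: adjusting the volume.}
Let $V\to\infty$ through all multiples of $1/d!$.
As $\det\Lambda^t=t^{-d-1}\det\Lambda_n$, we can choose $t=t(V)$ so that $V\det\Lambda^t\to\vol(K\cap T)-v_0/2$.

For $X\in\cX^t$, let $P_X$ be the convex hull of $X$ and all points of $\Lambda^t$ in $(K\cap T)\setminus\bigcup C_i$.
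The vertices of $P_X$ in $\bigcup C_i$ are exactly the points of $X$.
The volume of $P_X$ lies between $\vol(K\cap T)-v_0/4-o(1)$ and $\vol(K\cap T)$.
So for large $V$ it exceeds $V\det\Lambda^t$ by an amount in $(0,v_0)$. This amount equals $N\det\Lambda^t/d!$ for an integer $N$.

Write $\Lambda^t=\bigoplus_iW_i^{-1}\bZ$, and put $J_i=a'W_i$, so that $N<J_1\cdots J_d$.
We can then write
\[
N=\sum_{i=1}^dn_i\,J_1\cdots J_{i-1}\qquad\text{with integers }0\le n_i<J_i~.
\]
Since $W_d$ divides each $W_i$, the vectors $f_i/W_i$ at any corner form a basis of $\Lambda^t$.
The polytope $P_X$ contains the corners and lies in $T$.
So for integers $1\le j_i\le J_i$, cutting it along the hyperplane through the points $v+j_if_i/W_i$ leaves a $\Lambda^t$-polytope, and removes volume $j_1\cdots j_d\det\Lambda^t/d!$.
There are $2^{d-1}\ge d$ corners.
For each $i$ with $n_i>0$, cut the $i$th corner with $(j_1,\dots,j_d)=(J_1,\dots,J_{i-1},n_i,1,\dots,1)$.

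The result is a $\Lambda^t$-polytope in $K$ of volume exactly $V\det\Lambda^t$, and it still determines $X$.
By Lemma~\ref{lem:local}, each class arises at most $V^{O(1)}$ times.
Since $V\det\Lambda^t\le\vol K$, inequality \eqref{eq:final} gives
\[
\liminf_{V\to\infty}V^{-\alpha}\log N_d(V)\ge\bar c-O(\eta)~.
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\end{document}
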